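\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hfill\rule{4pt}{8pt}\par\vspace{\baselineskip}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{co}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\def\ot{\otimes}
\def\ra{\rightarrow}
\def\B{\mathcal{B}}
\def\tB{\widetilde{\mathcal{B}}}
\def\C{\mathcal{C}}
\def\cZ{\mathcal{Z}}
\def\cO{\mathcal{O}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\pp{\mathfrak{p}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ltr}{ltr}
\DeclareMathOperator{\rtr}{rtr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\qexp}{qexp}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
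\title{Cauchy's Theorem and Cyclotomic Dimensions\\
without Semisimplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the dimension of any finite dimensional Hopf algebra in
characteristic zero has the same prime divisors as its quasi-exponent.
This extends Cauchy's theorem from finite groups and semisimple Hopf
algebras to all finite dimensional Hopf algebras. More generally, let
$\C$ be any finite tensor category in characteristic zero, of
quasi-exponent $N$. We show that the Frobenius-Perron dimensions of
its objects are integers of the $N$-th cyclotomic field, and that the
Frobenius-Perron dimension of $\C$ and $N$ are divisible by the same
prime ideals. As a consequence, a prime that divides the dimension of
a Hopf algebra divides the dimension of any Hopf subalgebra containing
the coradical. We also show that the order of the antipode, unlike the
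quasi-exponent, is not invariant under twisting.
\end{abstract}

\section{Introduction and Preliminaries}

By the theorems of Lagrange and Cauchy, the order and the exponent of
a finite group have the same prime divisors. Etingof and Gelaki asked
in \cite{eg1} whether Cauchy's theorem holds for semisimple Hopf
algebras. This was proved by Kashina, Sommerh\"auser and Zhu
\cite{ksz}, and extended by Ng and Schauenburg \cite{ns} to semisimple
quasi-Hopf algebras. Bruillard, Ng, Rowell and Wang \cite{bnrw} proved
a version for the global dimension of a spherical fusion category, and
used it to establish rank finiteness for modular categories. A second
basic arithmetic fact is the theorem of Etingof, Nikshych and Ostrik
\cite{eno} that Frobenius-Perron dimensions in a fusion category are
cyclotomic integers. The proofs of all these results depend on
semisimplicity. They use a normalized integral, an invertible
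$S$-matrix, or a formula with the global dimension in the denominator.

What remains without semisimplicity is the Frobenius structure given
by the integrals. Casta\~no Iglesias, D\u{a}sc\u{a}lescu and
N\u{a}st\u{a}sescu \cite{cdn} studied it from the coalgebra side. For
a unimodular Hopf algebra they identified the Nakayama automorphism
with the square $S^2$ of the antipode, and showed that the coalgebra
is symmetric precisely when $S^2$ is implemented by an invertible
element of the dual. For the Drinfeld double of a finite dimensional
Hopf algebra $H$ there is a canonical element implementing $S^2$, the
Drinfeld element $u$. It may have infinite order, but in
characteristic zero some power $u^N$ is unipotent. The least such $N$
is the {\it quasi-exponent} of $H$, introduced in \cite{eg2} and
extended to tensor categories in \cite{et}. For semisimple $H$ it is
the exponent.

The main aim of this paper is to prove both arithmetic theorems for an
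arbitrary finite tensor category $\C$ in characteristic zero. If $N$
is the quasi-exponent of $\C$, we show that {\it all Frobenius-Perron
dimensions in $\C$ lie in $\ZZ[\zeta_N]$, and $\FPdim(\C)$ and $N$ are
divisible by the same prime ideals of this ring}. No semisimplicity,
unimodularity or pivotal structure is assumed. As far as we know,
neither assertion was known in this generality, and the second one is
new already for Hopf algebras.\\

In Section 2 we adjoin a twist to a braided category and compute a
partial closure of a braid. In Section 3 we construct a trace map on
the coend, and use it to show that certain traces of rotations on the
tensor powers $P^{\ot n}$ of a projective object depend polynomially
on $n$, for $n\equiv 1\pmod N$. These traces are variants of the
higher Frobenius-Schur indicators of \cite{ksz}, \cite{ns}. Linear
recurrences for indicators of non-semisimple Hopf algebras were found
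in \cite{kmn}, and related to the quasi-exponent in \cite{sh1}. In
Section 4 we use the congruence between the trace of a rotation of
prime power order and the dimension of the space on which it acts; the
idea of deriving Cauchy's theorem from this congruence comes from
\cite{ksz}. The new step is to evaluate our polynomials at $n=0$.
Their constant terms are determined by Chebotarev's theorem, using
large primes, and are then approximated $p$-adically at any prime $p$
not dividing $N$. In Section 5 we prove the converse divisibility, and
in Section 6 we deduce the main theorem. Section 7 contains the
applications to Hopf algebras, including a refinement of a finiteness
result of \cite{cdn} and a negative answer to the question, studied by
Negron and Ng \cite{nn}, whether the order of the antipode is
invariant under twisting.\\

We work over $\CC$. This is no restriction in characteristic zero,
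since a finite tensor category or a finite dimensional Hopf algebra is
defined over a finitely generated field. We write $\zeta_n$ for a
primitive $n$-th root of unity and $\mu_n$ for the group it generates.
For tensor categories we refer to \cite{egno}, and we omit the
associativity constraints. The left dual of $X$ is $X^*$, with
$\ev_X:X^*\ot X\ra\one$ and $\coev_X:\one\ra X\ot X^*$. The
eigenvalues of an endomorphism of an object are the roots of its
minimal polynomial.

Let $\C$ be a finite tensor category with simple objects $X_i$ and
projective covers $P_i$. We write $d(X)=\FPdim(X)$ and $d_i=d(X_i)$.
The $d_i$ are positive algebraic integers, and
$\FPdim(\C)=\sum_i d_i\,d(P_i)$. Projective objects are injective and
form a tensor ideal. Thus the free abelian group $K_0(\C)$ on the
classes $[P_i]$ is a ring, in general without unit. The element
$R=\sum_i d_i[P_i]$ of $K_0(\C)\ot\CC$ satisfies
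\begin{equation}\label{regular}
R^2=\FPdim(\C)\,R .
\end{equation}
Every simple object $Z$ is the socle of exactly one $P_i$, and then
$d(Z)=d_i$. For these facts see \cite[Sections 6.1 and 6.4]{egno}.

Let $\B$ be a finite tensor category with braiding $c$, and let
$m_{X,Y}=c_{Y,X}c_{X,Y}$ be the monodromy. By a theorem of Etingof
\cite{et}, there is $N\geq1$ such that $m_{X,Y}^N$ is unipotent for
all $X,Y$. We denote the least such $N$ by $N(\B)$. Let
$L=\int^{X}X^*\ot X$ be the coend, with universal dinatural family
$i_X:X^*\ot X\ra L$. Define $\lambda_W:L\ot W\ra W$ and
$\omega:L\ot L\ra\one$ by
$$\lambda_W(i_X\ot 1)=(\ev_X\ot 1)(1\ot m_{X,W}),\qquad
\omega(1\ot i_Y)=\ev_Y(\lambda_{Y^*}\ot 1).$$
Following Lyubashenko \cite{lyu}, $\B$ is called {\it non-degenerate}
if the pairing $\omega$ is non-degenerate.

The center $\cZ(\C)$ of a finite tensor category is a braided finite
tensor category, and $\qexp(\C)$ is by definition $N(\cZ(\C))$. The
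center is factorizable \cite[Proposition 8.6.3]{egno}, hence
non-degenerate by \cite[Theorem 1.1]{sh2}. If $I$ is the right adjoint
of the forgetful functor $\cZ(\C)\ra\C$, then by
\cite[Theorem 7.16.6 and Lemma 6.2.4]{egno}
\begin{equation}\label{center}
\FPdim(\cZ(\C))=\FPdim(\C)^2,\qquad d(I(X))=\FPdim(\C)\,d(X).
\end{equation}

In Sections 2--5, $\B$ is a non-degenerate braided finite tensor
category, $N=N(\B)$ and $D=\FPdim(\B)$, and the symbols $P_i,d_i,R$
refer to $\B$.

\section{The ribbon extension}

The category $\B$ need not have a twist, but it has a canonical
candidate for the square of one. This is the natural automorphism
$\vartheta$ of the identity functor determined by
\begin{equation}\label{casimir}
m_{X,X^*}\coev_X=(\vartheta_X^{-1}\ot 1)\coev_X .
\end{equation}
For modules over a quasitriangular Hopf algebra it is the action of
$(uS(u))^{-1}$. It satisfies the standard identities
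$$\ev_X m_{X^*,X}=\ev_X(1\ot\vartheta_X^{-1}),\quad
\vartheta_{X^*}=(\vartheta_X)^*,\quad
\vartheta_{X\ot Y}=(\vartheta_X\ot\vartheta_Y)m_{X,Y}^2 .$$
We adjoin a square root of $\vartheta$, as in \cite{rt}, \cite{kt}.
Let $\tB$ be the category of pairs $(X,t)$ with $X\in\B$,
$t\in\End(X)$ and $t^2=\vartheta_X$, whose morphisms are the morphisms
of $\B$ commuting with $t$. Put
$$(X,t)\ot(Y,t')=(X\ot Y,(t\ot t')m_{X,Y}),\qquad (X,t)^*=(X^*,t^*).$$
By the identities above, $\tB$ is a ribbon category, with the braiding
and the left duality of $\B$ and with twist $\theta_{(X,t)}=t$. We
call $(X,t)$ a {\it lift} of $X$, and we often denote it again by $X$.

\begin{lemma}\label{lifts}
(i) $\tB$ is a finite tensor category, and every object of $\B$ has a
lift. Each $P_i$ has exactly two lifts $(P_i,\pm t)$, and these are
the indecomposable projective objects of $\tB$.\\
(ii) If $s$ is an eigenvalue of the twist of an object of $\tB$, then
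$s^2\in\mu_N$.
\end{lemma}
{\bf Proof:} (i) The endomorphisms of the identity functor of $\B$
form a finite dimensional commutative algebra, so $\vartheta$ has a
square root $r$ in it. A pair $(X,t)$ is a lift if and only if
$tr_X^{-1}$ is an involution. Splitting $X$ by this involution gives
an equivalence $\tB\simeq\B\oplus\B$ of abelian categories, and the
assertions follow.

(ii) Since $m_{X,X^*}$ commutes with $\vartheta_X\ot1$, relation
(\ref{casimir}) shows that a polynomial annihilating $m_{X,X^*}$ also
annihilates $\vartheta_X^{-1}$. \qed

For $X\in\tB$ we have the second duality
$\widetilde{\ev}_X:X\ot X^*\ra\one$,
$\widetilde{\coev}_X:\one\ra X^*\ot X$, where
\begin{equation}\label{tcoev}
\widetilde{\coev}_X=(1\ot\theta_X)c_{X,X^*}\coev_X
=(1\ot\theta_X^{-1})c_{X^*,X}^{-1}\coev_X .
\end{equation}
We denote by $\ltr_X$ and $\rtr_X$ the partial traces over a factor
$X$ placed on the left and on the right, respectively. Thus
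$\ltr_X(b)=(\ev_X\ot1)(1\ot b)(\widetilde{\coev}_X\ot1)$, and
$\ltr_X(c_{X,X})=\rtr_X(c_{X,X})=\theta_X$.

In a tensor product of several objects of $\tB$, let $\sigma_j$ be the
braiding of the factors in positions $j$ and $j+1$, and let $t_j$ be
the twist of the factor in position $j$. Morphisms are composed from
right to left, so $\beta_n=\sigma_1\cdots\sigma_{n-1}$ moves the
$n$-th factor to the front. The braid relations give
\begin{equation}\label{braid}
\beta_n\sigma_j=\sigma_{j+1}\beta_n\;\;(j\leq n-2),\qquad
\beta_n^2\sigma_{n-1}=\sigma_1\beta_n^2,\qquad
\beta_n^2t_{n-1}=t_1\beta_n^2 .
\end{equation}
For $P\in\tB$ we call $E_n=\beta_nt_n\in\End(P^{\ot n})$ the
{\it rotation}. Since $\beta_n^n$ is the full twist braid, we have
\begin{equation}\label{rotation}
E_n^n=\beta_n^n\,t_1\cdots t_n=\theta_{P^{\ot n}},\qquad
\rtr_P(\beta_{n+1})=E_n .
\end{equation}

The next lemma says that if we close $n$ strands of $\beta_{n+1}$
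around a strand labelled $W$, we obtain one strand winding $n$ times
around $W$.

\begin{lemma}\label{winding}
Let $P,W\in\tB$, $n\geq0$ and $X=P^{\ot n}$. Put
$A_W=(\theta_P\ot1)m_{P,W}$ and
$$b_n=(m_{X,W}\ot1_P)(1_X\ot c_{P,W})(\beta_{n+1}\ot1_W):
X\ot P\ot W\ra X\ot W\ot P .$$
Then $\ltr_X(b_n)=c_{P,W}A_W^n$.
\end{lemma}
{\bf Proof:} We have $b_0=c_{P,W}$. Let $n\geq1$. Since
$m_{X,W}=\sigma_n\cdots\sigma_1\sigma_1\cdots\sigma_n$, the first
relation in (\ref{braid}) gives
\begin{eqnarray*}
b_n&=&(\sigma_n\cdots\sigma_1)\,\beta_{n+2}\,(\sigma_1\cdots\sigma_n)\\
&=&(\sigma_n\cdots\sigma_2)\,\beta_{n+2}^2\\
&=&(\sigma_n\cdots\sigma_2)\,\sigma_2\,\sigma_1\,
(\sigma_2\cdots\sigma_{n+1})^2 .
\end{eqnarray*}
In the last word $\sigma_1$ occurs only once, and it braids two copies
of $P$. Taking the partial trace over the first factor and renumbering
the others, we get
$$\ltr_P(b_n)=(\sigma_{n-1}\cdots\sigma_1)\,\sigma_1t_1\,
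\beta_{n+1}^2 .$$
For $n=1$ this is $\sigma_1t_1\sigma_1^2=b_0A_W$. For $n\geq2$, by the
other two relations in (\ref{braid}), it is
$$(\sigma_{n-1}\cdots\sigma_2)\,\sigma_1^2t_1\,\beta_{n+1}^2
=(\sigma_{n-1}\cdots\sigma_2)\,\beta_{n+1}^2\,\sigma_n^2t_n
=b_{n-1}(1\ot A_W).$$
The result follows by induction. \qed

\section{A trace map on the coend}

In this section $P$ is a projective object of $\B$ with a fixed lift,
and $L$ is the coend of $\B$. We consider the finite dimensional space
$$T=\Hom_{\B}(P,L\ot P).$$
For $X\in\tB$ and $g\in\End_{\tB}(X\ot P)$ we define an element of $T$
by
$$[g]=(i_X\ot1_P)(1_{X^*}\ot g)(\widetilde{\coev}_X\ot1_P).$$
For $f\in T$ and $W\in\B$ we put
$$\Phi_W(f)=(\lambda_W\ot1_P)(1_L\ot c_{P,W})(f\ot1_W):
P\ot W\ra W\ot P .$$
Take $X=P^{\ot n}$, $g=\beta_{n+1}$ and any lift of $W$. By the
definition of $\lambda_W$ we have
$\Phi_W([\beta_{n+1}])=\ltr_X(b_n)$, so Lemma \ref{winding} gives
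\begin{equation}\label{phi}
\Phi_W([\beta_{n+1}])=c_{P,W}A_W^n .
\end{equation}

\begin{lemma}\label{faithful}
If $f\in T$ and $\Phi_W(f)=0$ for all $W\in\B$, then $f=0$.
\end{lemma}
{\bf Proof:} Let
$f'=(1_L\ot\widetilde{\ev}_P)(f\ot1):P\ot P^*\ra L$. By the naturality
of the braiding,
$$\lambda_W(f'\ot1_W)=(1_W\ot\widetilde{\ev}_P)(\Phi_W(f)\ot1_{P^*})
(1_P\ot c_{P^*,W})=0$$
for all $W$. Hence $\omega(f'\ot i_Y)=0$ for all $Y$, and so
$\omega(f'\ot1_L)=0$. Since $\omega$ is non-degenerate, $f'=0$, and
then $f=0$. \qed

For $h\in\End_{\B}(X)$ and $Z\in\B$, we denote by $\Tr_Z(h)$ the
ordinary trace of the linear map induced by $h$ on $\Hom_{\B}(Z,X)$.
The projectivity of $P$ is used in the following lemma.

\begin{lemma}\label{trace}
For any $Z\in\B$ there is a linear map $\tau:T\ra\CC$ such that
$$\tau([g])=\Tr_Z\big(\rtr_P(g)\,\theta_X^{-1}\big)$$
for all $X\in\tB$ and $g\in\End_{\tB}(X\ot P)$.
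\end{lemma}
{\bf Proof:} For $Y\in\B$ and $f\in\Hom_{\B}(P,Y\ot P)$ put
$$\overline f=(1_Y\ot\widetilde{\ev}_P)(f\ot1)\coev_P\in
\Hom_{\B}(\one,Y).$$
The map $f\mapsto\overline f$ is natural in $Y$. For $X,X'\in\B$ we
also have the bijection
$$\kappa:\Hom_{\B}(X,X')\ra\Hom_{\B}(\one,X^*\ot X'),\qquad
\kappa(h)=(1\ot h)c_{X^*,X}^{-1}\coev_X ,$$
which is natural in $X$ and $X'$. Define
$$\tau_X:\Hom_{\B}(P,X^*\ot X\ot P)\ra\CC,\qquad
\tau_X(f)=\Tr_Z(\kappa^{-1}(\overline f)).$$
This family is dinatural. Indeed, let $k:X\ra X'$ and
$f:P\ra X'^*\ot X\ot P$, and write $\overline f=\kappa(h)$ with
$h:X'\ra X$. Then
$$\tau_X((k^*\ot1\ot1)f)=\Tr_Z(hk)=\Tr_Z(kh)
=\tau_{X'}((1\ot k\ot1)f).$$
Since $P$ is projective, $\Hom_{\B}(P,-\ot P)$ is an exact functor
from $\B$ to finite dimensional vector spaces. As $\B$ is finite, this
functor has a right adjoint, so it preserves coends. Therefore there
is a linear map $\tau:T\ra\CC$ with $\tau((i_X\ot1)f)=\tau_X(f)$ for
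all $X$ and $f$.

Now let $f=(1\ot g)(\widetilde{\coev}_X\ot1)$. By (\ref{tcoev}),
$$\overline f=(1\ot\rtr_P(g))\,\widetilde{\coev}_X
=\kappa(\rtr_P(g)\theta_X^{-1}),$$
and this gives the required formula. \qed

\begin{theorem}\label{polynomial}
Let $P$ be an indecomposable projective object of $\B$, and let
$Z\in\B$. Then there is a polynomial $Q$ with algebraic coefficients
such that for every positive integer $n\equiv1\pmod N$, the number
$Q(n)$ is a sum of exactly $\dim\Hom_{\B}(Z,P^{\ot n})$ elements of
$\mu_n$.
\end{theorem}
{\bf Proof:} Fix a lift of $P$. Since $\End(P)$ is local, $\theta_P$
has a single eigenvalue $s$. For $n\geq1$ put
$$F_n=(s^{-1}E_n)^{1-n},\qquad \nu_n=\Tr_Z(F_n).$$
By (\ref{rotation}) we have $F_n=s^{n-1}E_n\theta_{P^{\ot n}}^{-1}$,
and so by Lemma \ref{trace}
\begin{equation}\label{nu}
\nu_n=s^{n-1}\tau([\beta_{n+1}]).
\end{equation}

The morphisms $\theta_P\ot1$ and $m_{P,W}$ commute, and $s^2\in\mu_N$
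by Lemma \ref{lifts}. Hence the eigenvalues of $sA_W$ lie in $\mu_N$.
Choose $e$ such that the polynomial $(x^N-1)^e=\sum_ja_jx^j$
annihilates $sA_W$ for $W=\bigoplus_iP_i$. By naturality it
annihilates $sA_W$ for every $W$. It follows from (\ref{phi}) and
Lemma \ref{faithful} that
$$\sum_ja_js^{n+j}[\beta_{n+j+1}]=0$$
in $T$, and then from (\ref{nu}) that $\sum_ja_j\nu_{n+j}=0$ for all
$n\geq1$. In other words, the $e$-th differences of the sequence
$\nu_1,\nu_{1+N},\nu_{1+2N},\ldots$ vanish. So there is $Q\in\CC[x]$
with $Q(n)=\nu_n$ for all positive $n\equiv1\pmod N$.

On the other hand, $(s^{-1}E_n)^n=s^{-n}\theta_{P^{\ot n}}$ is the
product of the unipotent morphisms $s^{-1}t_j$, $1\leq j\leq n$, and
the morphisms $m_{P^{\ot j},P}\ot1$, $1\leq j<n$. All of these
commute, so the eigenvalues of $(s^{-1}E_n)^n$ lie in $\mu_N$. If
$n\equiv1\pmod N$, it follows that $F_n^n$ is unipotent. Thus the
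eigenvalues of $F_n$ on $\Hom_{\B}(Z,P^{\ot n})$ lie in $\mu_n$, and
$Q(n)$ is their sum. Finally, $Q$ takes algebraic values at infinitely
many integers, so its coefficients are algebraic. \qed

\section{Cyclotomic dimensions and Cauchy's theorem}

For a simple object $Z$ of $\B$, let $Q_{Z,i}$ be the polynomial given
by Theorem \ref{polynomial} for $P=P_i$. Let $K\subset\CC$ be a finite
Galois extension of $\QQ$ containing $\zeta_N$, the numbers $d_i$ and
the coefficients of all the $Q_{Z,i}$, and let $\cO$ be its ring of
integers. Note that $Q_{Z,i}(n)\in\cO$ for positive
$n\equiv1\pmod N$.

\begin{lemma}\label{congruence}
Let $\pp$ be a prime ideal of $\cO$ above the prime number $p$, and
let $n$ be a power of $p$ with $n\equiv1\pmod N$. Then for any simple
$Z$ and any $\gamma\in\Gal(K/\QQ)$ we have
$$\gamma(d(Z))\,\gamma(D)^{n-1}\equiv
\sum_i\gamma(d_i)^n\,Q_{Z,i}(n)\pmod{\pp}.$$
\end{lemma}
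{\bf Proof:} Let $h:K_0(\B)\ot\cO\ra\cO$ be the $\cO$-linear map with
$h([P])=\dim\Hom(Z,P)$ for projective $P$, and let
$R^\gamma=\sum_i\gamma(d_i)[P_i]$. Then $h(R^\gamma)=\gamma(d(Z))$.
The structure constants of $K_0(\B)$ are integers, so (\ref{regular})
gives $(R^\gamma)^n=\gamma(D)^{n-1}R^\gamma$. Thus the left hand side
of the congruence is $h((R^\gamma)^n)$.

Since $\B$ is braided, $K_0(\B)$ is commutative, and therefore
$(R^\gamma)^n\equiv\sum_i\gamma(d_i)^n[P_i^{\ot n}]$ modulo $p$. Every
element of $\mu_n$ is congruent to $1$ modulo every prime above $p$ in
the ring of all algebraic integers. Hence
$h([P_i^{\ot n}])\equiv Q_{Z,i}(n)\pmod\pp$ by Theorem
\ref{polynomial}, and the result follows. \qed

\begin{proposition}\label{cyclotomic}
For any simple object $Z$ of $\B$ we have
\begin{equation}\label{constant}
\sum_id_i\,Q_{Z,i}(0)=d(Z).
\end{equation}
Moreover, $d(Z)$ and $D$ belong to $\ZZ[\zeta_N]$.
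\end{proposition}
{\bf Proof:} Let $\gamma\in\Gal(K/\QQ(\zeta_N))$. By Chebotarev's
density theorem there are infinitely many unramified primes $\pp$ of
$\cO$ with Frobenius automorphism $\gamma^{-1}$. If $p$ is the prime
number below such a $\pp$, then $\gamma(x)^p\equiv x\pmod\pp$ for all
$x\in\cO$. We discard the finitely many $\pp$ that divide $N$ or a
denominator of a coefficient of some $Q_{Z,i}$. For the remaining ones
we have $p\equiv1\pmod N$, because $\gamma$ fixes $\zeta_N$, and also
$Q_{Z,i}(p)\equiv Q_{Z,i}(0)\pmod\pp$.

Apply Lemma \ref{congruence} with $n=p$ and multiply by $\gamma(D)$.
We obtain
$$\gamma(d(Z))\,D\equiv\gamma(D)\sum_id_i\,Q_{Z,i}(0)\pmod\pp .$$
The two sides do not depend on $\pp$, and they are congruent modulo
infinitely many primes, so they are equal. For $\gamma=1$ this is
(\ref{constant}). For arbitrary $\gamma$ it then says that $\gamma$
fixes $d(Z)/D$. Hence $d(Z)/D\in\QQ(\zeta_N)$. Taking $Z=\one$ we see
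that $D\in\QQ(\zeta_N)$, and then $d(Z)\in\QQ(\zeta_N)$ for all $Z$.
These numbers are algebraic integers, so they lie in $\ZZ[\zeta_N]$.
\qed

Relation (\ref{constant}) was obtained from large primes. We now use
it at an arbitrary prime not dividing $N$.

\begin{proposition}\label{cauchy}
A prime ideal of $\ZZ[\zeta_N]$ that divides $D$ also divides $N$.
\end{proposition}
{\bf Proof:} Let $\pp$ be a prime of $\cO$ above a prime number $p$
that does not divide $N$. We have to show that $D\notin\pp$. Consider
the polynomial $Q=\sum_id_iQ_{\one,i}$. By (\ref{constant}) we have
$Q(0)=1$. Choose $n=p^k$ with $k$ divisible by the order of $p$ modulo
$N$ and by the residue degree of $\pp$, and so large that $Q(n)-Q(0)$
has positive valuation at $\pp$. Then $n\equiv1\pmod N$ and
$d_i^n\equiv d_i\pmod\pp$. Lemma \ref{congruence}, with $Z=\one$ and
$\gamma=1$, gives
$$D^{n-1}\equiv\sum_id_i^n\,Q_{\one,i}(n)\equiv Q(n)\equiv1\pmod\pp ,$$
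and this ends the proof. \qed

\section{The converse of Cauchy's theorem}

We fix a prime number $p$. The twist of an indecomposable projective
object of $\tB$ has a single eigenvalue, which is a root of unity by
Lemma \ref{lifts}. We call the object {\it $p$-singular} if the order
of this eigenvalue is divisible by $p$, and {\it $p$-regular}
otherwise.

\begin{lemma}\label{singular}
There is an integer $a\geq0$ with the following property. For any
$x\in K_0(\tB)\ot\ZZ[\zeta_N]$ and any $k\geq a$, the coefficient in
$x^{p^k}$ of any $p$-singular indecomposable projective object is
divisible by $p^{k-a}$.
\end{lemma}
{\bf Proof:} The category $\tB$ is equivalent to the category of
modules over a finite dimensional algebra. The tensor product is then
given by a finite dimensional bimodule, and the associativity and unit
constraints, the braiding and the twist are given by finitely many
matrices. Hence all these data, together with the simple and the
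indecomposable projective objects, are defined over a finitely
generated subfield $F$ of $\CC$. The algebraic numbers in $F$ form a
number field, so there is $a$ such that $p^{k-a}$ divides
$[F(\zeta_{p^{k+1}}):F]$ for all $k\geq a$.

Let $Y_1,\ldots,Y_r$ be the indecomposable projective objects of
$\tB$, let $Y$ be their direct sum, and let $n=p^k$. For
$\alpha=(\alpha_1,\ldots,\alpha_r)$ with sum $n$, let
$Y^\alpha\subseteq Y^{\ot n}$ be the direct sum of the products
$Y_{j_1}\ot\cdots\ot Y_{j_n}$ in which each $Y_j$ occurs $\alpha_j$
times. If $x=\sum_jx_j[Y_j]$, then
$$x^n=\sum_\alpha x_1^{\alpha_1}\cdots x_r^{\alpha_r}\,[Y^\alpha].$$
Let $Z$ be the socle of a $p$-singular $Y_j$. The multiplicity of
$Y_j$ in $Y^\alpha$ is the dimension of
$M=\Hom_{\tB}(Z,Y^\alpha)$, so it is enough to show that $p^{k-a}$
divides $\dim M$.

The rotation $E_n$ of $Y^{\ot n}$ preserves $Y^\alpha$, so it acts on
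$M$, and its characteristic polynomial on $M$ has coefficients in $F$.
By (\ref{rotation}) and the naturality of the twist, $E_n^n$ acts on
$M$ as the scalar $\theta_Z$, a root of unity of order divisible by
$p$. Hence every eigenvalue of $E_n$ on $M$ is a root of unity of
order divisible by $p^{k+1}$. It follows that the degree of every
irreducible factor over $F$ of the characteristic polynomial is
divisible by $[F(\zeta_{p^{k+1}}):F]$, and so by $p^{k-a}$. \qed

\begin{proposition}\label{lagrange}
A prime ideal of $\ZZ[\zeta_N]$ that divides $N$ also divides $D$.
\end{proposition}
{\bf Proof:} Let $\pp$ be a prime of $\ZZ[\zeta_N]$ above $p$ with
$D\notin\pp$. We show that $p$ does not divide $N$. Choose a lift
$\widetilde P_i$ of each $P_i$, taking a $p$-regular one if there is
one, and put $x=\sum_id_i[\widetilde P_i]$. Its coefficients lie in
$\ZZ[\zeta_N]$ by Proposition \ref{cyclotomic}. The forgetful functor
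sends $x^n$ to $R^n=D^{n-1}R$. Thus the coefficients in $x^n$ of the
two lifts of $P_i$ have sum $D^{n-1}d_i$. The valuation of this number
at $\pp$ is finite and independent of $n$. By Lemma \ref{singular} the
two lifts cannot both be $p$-singular, so every $\widetilde P_i$ is
$p$-regular.

We claim that all indecomposable summands of
$\widetilde P_i\ot\widetilde P_j$ are $p$-regular. The eigenvalues of
the twists of the two lifts of an indecomposable projective differ by
a sign. If $p$ is odd, both lifts are therefore $p$-regular, and the
claim is clear. If $p=2$, the lift of $P_i$ other than
$\widetilde P_i$ is $p$-singular. So for $n=2^k$, $k\geq a$, Lemma
\ref{singular} gives $x^n\equiv D^{n-1}x$ modulo $2^{k-a}$. Using this
for $n$ and for $2n$ we obtain
$$D^{2n-2}x^2\equiv x^{2n}\equiv D^{2n-1}x\pmod{2^{k-a}}.$$
Since $D\notin\pp$ and $k$ is arbitrary, $x^2=Dx$. The $d_i$ are
positive real numbers, so every indecomposable summand of
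$\widetilde P_i\ot\widetilde P_j$ is one of the $\widetilde P_l$. This
proves the claim.

Now we have
$$m_{P_i,P_j}=\theta_{\widetilde P_i\ot\widetilde P_j}\,
(\theta_{\widetilde P_i}^{-1}\ot\theta_{\widetilde P_j}^{-1}).$$
The two factors commute, and their eigenvalues have order prime to
$p$. So the eigenvalues of $m_{P_i,P_j}$ have order prime to $p$.
Every object is a quotient of a direct sum of $P_i$'s, hence the same
is true for all $m_{X,Y}$. Thus $p$ does not divide $N$. \qed

\section{Finite tensor categories}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\C$ be a finite tensor category and let $N=\qexp(\C)$. Then the
following assertions hold.\\
(1) $\FPdim(X)\in\ZZ[\zeta_N]$ for any object $X$ of $\C$.\\
(2) A prime ideal of $\ZZ[\zeta_N]$ divides $\FPdim(\C)$ if and only
if it divides $N$.
\end{theorem}
{\bf Proof:} The category $\B=\cZ(\C)$ is non-degenerate and
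$N(\B)=N$. By Proposition \ref{cyclotomic} the Frobenius-Perron
dimension of any object of $\B$ lies in $\ZZ[\zeta_N]$. By
(\ref{center}) we have $d(X)=d(I(X))/d(I(\one))\in\QQ(\zeta_N)$. Since
$d(X)$ is an algebraic integer, we obtain (1). Assertion (2) follows
from Propositions \ref{cauchy} and \ref{lagrange}, because
$\FPdim(\B)=\FPdim(\C)^2$. \qed

As a consequence, the known restrictions on small dimensions in fusion
categories hold in all finite tensor categories.

\begin{co}
Let $X$ be a non-zero object of a finite tensor category. Then
$\FPdim(X)$ is totally real. If $\FPdim(X)<2$, then
$\FPdim(X)=2\cos(\pi/n)$ for some integer $n\geq3$. If
$2<\FPdim(X)<76/33$, then $\FPdim(X)$ is one of the numbers
$$\frac{\sqrt7+\sqrt3}{2},\quad\sqrt5,\quad1+2\cos\frac{2\pi}{7},\quad
\frac{1+\sqrt5}{\sqrt2},\quad\frac{1+\sqrt{13}}{2}.$$
\end{co}
{\bf Proof:} By Theorem \ref{main}, $\FPdim(X)$ is a real cyclotomic
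integer, hence it is totally real. It is the spectral radius of an
integer matrix, so it is the largest of the absolute values of its
conjugates. Real cyclotomic integers with this property in the two
intervals are as listed, by a theorem of Kronecker and by a theorem of
Calegari, Morrison and Snyder \cite{cms}, respectively. \qed

\section{Hopf algebras}

Let $H$ be a finite dimensional Hopf algebra with antipode $S$. The
center of its category of modules is the category of modules over the
Drinfeld double $D(H)$, or equivalently of Yetter-Drinfeld modules
over $H$. The Drinfeld element $u$ acts on such a module by
$v\mapsto\sum S(v_{(-1)})\cdot v_{(0)}$. It is proved in \cite{eg2}
that the quasi-exponent $\qexp(H)$ of the category of $H$-modules,
defined above by the monodromy, is the least $N$ for which $u^N$ is
unipotent. The square of the antipode of $D(H)$ is conjugation by $u$,
and it has finite order by \cite{rad}. Hence $S^{2\qexp(H)}=1$.

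\begin{theorem}\label{hopf}
Let $H$ be a finite dimensional Hopf algebra, or more generally a
finite dimensional quasi-Hopf algebra. Then a prime number divides
$\dim H$ if and only if it divides $\qexp(H)$.
\end{theorem}
{\bf Proof:} The finite dimensional $H$-modules form a finite tensor
category of Frobenius-Perron dimension $\dim H$, so Theorem
\ref{main}(2) applies. \qed

The following was proved in \cite{eg2} for pointed Hopf algebras, and
we adapt the argument.

\begin{proposition}\label{coradical}
Let $H$ be a finite dimensional Hopf algebra and $A$ a Hopf subalgebra
containing the coradical of $H$. Then $\qexp(H)$ divides $\qexp(A)$.
\end{proposition}
{\bf Proof:} Let $N=\qexp(A)$. We first show that $S^{2N}=1$ on $H$.
The wedge powers $\wedge^{j+1}A$, $j\geq0$, form a Hopf algebra
filtration of $H$ (see \cite{ac}). Let $\bigoplus_jH(j)$ be the
associated graded Hopf algebra, so that $H(0)=A$. The space $H(1)$ is
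a Hopf bimodule over $A$. Hence $H(1)=VA$, where the space $V$ of
right coinvariants is a Yetter-Drinfeld module over $A$ for the
adjoint action. For $v\in V$ we have
$\Delta(v)=v\ot1+\sum v_{(-1)}\ot v_{(0)}$, so
$S(v)=-\sum S(v_{(-1)})v_{(0)}$ and
$$S^2(v)=\sum S(v_{(-1)})\,v_{(0)}\,S^2(v_{(-2)})
=\sum S(v_{(-1)})\cdot v_{(0)} .$$
Thus $S^2$ acts on $V$ as the Drinfeld element of $D(A)$, and $S^{2N}$
is unipotent on $V$. It is the identity on $A$, so it is unipotent on
$H(1)$. By the definition of the wedge, the iterated comultiplication
embeds $H(j)$ in $H(1)^{\ot j}$ for $j\geq1$. Therefore $S^{2N}$ is
unipotent on $H$. Since it has finite order, $S^{2N}=1$.

It follows that $u^N$ is central in $D(H)$, so it acts by a scalar on
any simple Yetter-Drinfeld module $M$. The space
$M'=\{v\in M\mid\sum v_{(-1)}\ot v_{(0)}\in A\ot M\}$ contains the
socle of the comodule $M$, so it is non-zero. It is a Yetter-Drinfeld
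module over $A$ on which $u$ acts as the Drinfeld element of $D(A)$.
Hence the scalar is $1$, and $u^N$ is unipotent. \qed

\begin{co}\label{sameprimes}
Let $H$ be a finite dimensional Hopf algebra and $A$ a Hopf subalgebra
containing the coradical of $H$. Then $\dim H$ and $\dim A$ have the
same prime divisors.
\end{co}
{\bf Proof:} By Theorem \ref{hopf} and Proposition \ref{coradical}, a
prime dividing $\dim H$ divides $\dim A$. The converse follows from
the Nichols-Zoeller theorem \cite{nz}. \qed

\begin{co}
Let $A$ be a finite dimensional Hopf algebra, and let $V$ be a
Yetter-Drinfeld module over $A$ whose Nichols algebra
$\mathfrak{B}(V)$ is finite dimensional. Then every prime dividing
$\dim\mathfrak{B}(V)$ divides $\dim A$.
\end{co}
{\bf Proof:} The bosonization $\mathfrak{B}(V)\#A$ is a graded
coalgebra whose component of degree zero is $A$, so its coradical is
contained in $A$. Now apply Corollary \ref{sameprimes}. \qed

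It is shown in the last section of \cite{cdn} that if $H$ has a
non-zero integral and $A$ is a finite dimensional subcoalgebra, then
$A_\infty=\bigcup_{n\geq1}\wedge^nA$ is finite dimensional. For Hopf
subalgebras we can now determine the primes that occur in its
dimension.

\begin{co}
Let $H$ be a Hopf algebra with a non-zero integral, of any dimension,
and let $A$ be a finite dimensional Hopf subalgebra. Then
$\dim A_\infty$ and $\dim A$ have the same prime divisors.
\end{co}
{\bf Proof:} The space $A_\infty$ is a finite dimensional Hopf
subalgebra. The $\wedge^nA$ form a coalgebra filtration of it, so its
coradical lies in $A$, and Corollary \ref{sameprimes} applies. \qed

Finally we return to the Nakayama automorphism $S^2$. Its order
divides the quasi-exponent, which depends only on the tensor category
of modules. Negron and Ng \cite{nn} proved that the order of $S^2$ and
the traces of all powers of $S$ are invariant under Drinfeld twists
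for Hopf algebras with the Chevalley property, and left the general
case open. The reflection theory of Nichols algebras gives a negative
answer.

\begin{proposition}
For any even $n\geq4$ there are finite dimensional Hopf algebras $H$
and $H'$, symmetric as algebras, such that $H'$ is isomorphic to a
Drinfeld twist of $H$, while $S^2$ has order $2$ on $H$ and order $n$
on $H'$. In particular the traces of $S^4$ on $H$ and $H'$ are
different.
\end{proposition}
{\bf Proof:} Let $G=(\ZZ/n\ZZ)^2$, with generators $g_1,g_2$. Let $V$
be the Yetter-Drinfeld module over $G$ with basis $x_1,x_2$, where
$x_i$ has degree $g_i$, $g_i\cdot x_j=q_{ij}x_j$, and
$$q_{11}=q_{22}=-1,\qquad q_{12}=\zeta_n,\qquad q_{21}=1 .$$
The Nichols algebra $\mathfrak{B}(V)$ has dimension $4n$ (see
\cite{hec}); it is the positive part of a small quantum supergroup of
type $\mathfrak{sl}(2|1)$. In it we have $({\rm ad}\,x_1)(x_2)\neq0$
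and $({\rm ad}\,x_1)^2(x_2)=0$. So the reflection $V'$ of $V$ at the
first vertex has the basis $x_1'=x_1^*$,
$x_2'=({\rm ad}\,x_1)(x_2)$, with
$$q_{11}'=-1,\qquad q_{22}'=q_{11}q_{12}q_{21}q_{22}=\zeta_n .$$
The Nichols algebra $\mathfrak{B}(V')$ is a partial dualization of
$\mathfrak{B}(V)$ by \cite{hs}, and partially dualized Hopf algebras
have equivalent braided categories of Yetter-Drinfeld modules
\cite{bls}. Hence the doubles $H=D(\mathfrak{B}(V)\#\CC G)$ and
$H'=D(\mathfrak{B}(V')\#\CC G)$ have equivalent tensor categories of
modules, which means that $H'$ is isomorphic to a twist of $H$
\cite[Section 5.14]{egno}. A double is unimodular and the square of
its antipode is inner, so it is a symmetric algebra (see \cite{cdn}).

On the two bosonizations, $S^2$ fixes $G$ and multiplies $x_i$ by
$q_{ii}^{-1}$, respectively $x_i'$ by $(q_{ii}')^{-1}$. So it has
order $2$, respectively $n$, and passing to the double does not change
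this order. The trace of $S^4$ is $\dim H$ on $H$, while on $H'$ it is
a sum of $\dim H$ roots of unity that are not all equal to $1$. \qed

\end{document}
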